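# Finite-time blow-up of the velocity for three-dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the three-dimensional irrotational gravity water wave equations in deep water that start from a real-analytic, rapidly decaying graph and whose velocity and curvature become infinite in finite time. A narrow depression in the surface overturns and pinches off at one point. The neck radius obeys the logarithmically corrected square-root law predicted by Eggers, Fontelos, Leppinen and Snoeijer. The singularity is stable under small analytic axisymmetric perturbations. The data can be arbitrarily small in amplitude, velocity and energy, and in any Sobolev norm below the scaling exponent.

## 1. Introduction

An ideal irrotational fluid of infinite depth occupies $\Omega(t)\subset\mathbb R^3$, below a free surface $\Sigma(t)$. Its velocity is $v=\nabla\phi$, and

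$$
\Delta\phi=0\ \text{ in }\Omega(t),\qquad \Sigma(t)\text{ moves with }v,\qquad \phi_t+\tfrac12|\nabla\phi|^2+gz=0\ \text{ on }\Sigma(t).\tag{1.1}
$$

Here $z$ is the height and there is no surface tension. We write $r$ for the distance to the vertical axis.

### Previous results

Wu [1] proved local well-posedness for non-self-intersecting surfaces. Wu [2] and Germain, Masmoudi and Shatah [3] proved global regularity for small localized data. Zheng [4] weakened the localization. Ifrim, Pineau and Tataru [5] removed it, and require smallness only in the scale-invariant space $\dot B^2_{2,1}\times\dot B^{5/2}_{2,1}$.

For large smooth data, the known singularities of (1.1) are the splash and splat of Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [6], extended to three dimensions by Coutand and Shkoller [7]. There the surface touches itself, while the velocity and the curvature stay bounded. Liu and Pego [8] review the question of whether smooth data can produce a local loss of regularity.

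Loss of regularity is known in other settings.

- Córdoba, Enciso and Grubic [9] obtain blow-up for two-dimensional waves that already have corners.
- A closed cavity, forming a separate component of the boundary, can collapse completely. This occurs in Rayleigh's spherical solution [10] and in recent work of Luo and Yang [11].
- Carballeira, Castro-López, García-Juárez, Gómez-Serrano and Pasquariello [12] construct self-similar capillary waves, asymptotic to a wedge, that form a corner. Surface tension drives that singularity.

The pinch-off of a cavity has been studied by experiments, numerics and formal asymptotics [13, 14, 15]. From a slender-body model, Eggers, Fontelos, Leppinen and Snoeijer [14] predicted that the neck radius has local exponent $\frac12+\frac1{4\sqrt{\log(1/\tau)}}$, where $\tau$ is the time remaining until pinch-off.

### The result

**Theorem 1.** Let $g\ge0$. There are radial real-analytic Schwartz functions $\eta_0,\psi_0$ on $\mathbb R^2$, a time $T<\infty$, and a smooth finite-energy solution of (1.1) on $[0,T)$ with $\Omega(0)=\{z<\eta_0\}$ and $\phi|_{\Sigma(0)}=\psi_0$, with the following properties. Put $\tau=T-t$ and $L=\log(1/\tau)$.

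**(a)** For $t<T$, $\Sigma(t)$ is a connected, embedded, real-analytic surface of revolution. It is a graph outside a compact set, where the elevation and the surface velocity are $O(r^{-3/2})$ together with all their derivatives.

**(b)** Near a point $P_*=(0,0,z_*)$ the surface forms a neck, whose minimal radius satisfies
$$
r_{\min}(t)=\tau^{1/2}\exp\Big(-\tfrac12\sqrt L+O(L^{1/4})\Big)\qquad(t\uparrow T).\tag{1.2}
$$

**(c)** The norm $\|v(t)\|_{L^\infty(\Omega(t))}$ is comparable to $r_{\min}/\tau=\tau^{-1/2+o(1)}$. At the neck one principal curvature has modulus $1/r_{\min}$.

**(d)** There is an axial length $H(t)=r_{\min}\exp\big(\frac12\sqrt L+O(L^{1/4})\big)$ such that, in the variables $r/r_{\min}$ and $(z-z_*)/H$, the neck converges locally uniformly to the hyperboloid $r^2=1+z^2$.

**(e)** Away from $P_*$, the surface is locally bounded in $C^{2,1/4}$ and the surface velocity in $C^{1,1/4}$, uniformly up to time $T$. The limiting surface has a double cusp at $P_*$.

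**(f)** Properties (a)–(e) persist under small axisymmetric perturbations of the data, in the analytic norm (4.2).

Formula (1.2) is the integrated form of the prediction of [14]. To our knowledge, this is the first proof that the velocity can blow up for (1.1) from smooth data with a connected, asymptotically flat surface. It is also the first rigorous derivation of (1.2) that we know of.

**Corollary 2.** Given $0\le s<2$ and $\varepsilon>0$, the solution can be chosen so that $T$, the energy, $\|\eta_0\|_\infty$, $\|v(0)\|_\infty$ and $\|\eta_0\|_{H^s}+\|\psi_0\|_{H^{s+1/2}}$ are all less than $\varepsilon$.

Thus small-data global regularity fails at every Sobolev exponent below the scaling exponent $2$ reached in [5].

Our singularity involves a change of topology. We do not decide whether a surface that stays uniformly chord-arc can lose regularity. We also claim no stability under non-axisymmetric perturbations, which are observed to alter the last stage of pinch-off [16].

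### Method

In parabolic coordinates the surface is a single graph, even after it overturns. Near the neck, its squared radius $A$ approximately solves $A_{tt}=A_t^2/(2\Lambda A)$, where $e^{-\Lambda/2}$ is the aspect ratio of the neck. This is the leading balance in [14]. It makes $\Lambda$ grow, so the approximation improves as $t\uparrow T$.

We justify this balance by an estimate for the Dirichlet–Neumann operator on complex strips, uniform in the thinness of the neck (Section 3). We then solve the equations on a sequence of time intervals, on each of which the neck length halves. The derivative loss is absorbed by narrowing the strip, as in the Ovsyannikov–Nirenberg–Nishida method [17], and rescaling restores the strip. Renormalization of this kind goes back, for blow-up problems, to Bricmont and Kupiainen [18].

We write $F\approx G$ if $F\lesssim G\lesssim F$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

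## 2. Parabolic coordinates

Let $X$ be a large parameter and $Y=X^8$. For $x\in\mathbb C^2$ put $x^2=x_1^2+x_2^2$. All dot products are bilinear. The map
$$
(x,p)\longmapsto\Big(\sqrt p\;x,\ \tfrac12(x^2-p-Y)\Big)
$$
is a diffeomorphism from $\mathbb R^2\times(0,\infty)$ onto $\mathbb R^3$ minus an upward vertical ray. For axisymmetric functions,
$$
\Delta\phi=\frac{\mathcal L\phi}{x^2+p},\qquad \mathcal L=\Delta_x+4\partial_p\,p\,\partial_p,\qquad|\nabla\phi|^2=\frac{|\nabla_x\phi|^2+4p\phi_p^2}{x^2+p}.
$$
With $y=\sqrt p$ we have $\mathcal L=\Delta_x+y^{-1}\partial_y\,y\,\partial_y$. This is the Laplacian of $\mathbb R^4$ on functions radial in the last two variables.

A smooth positive radial function $a(x)$ defines a fluid domain $\Omega=\{p>a(x)\}$. Its boundary is an embedded plane, on which
$$
r^2=x^2a,\qquad z=z_\Sigma:=\tfrac12(x^2-a-Y).
$$
For us $z_\Sigma$ is always bounded above. Then $\Omega$ lies in a half-space, so bounded harmonic functions obey the maximum principle. If $u$ is the bounded harmonic extension of a radial function $h$, set
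$$
Nh=\big(4a\,u_p-\nabla a\cdot\nabla_xu\big)\big|_{p=a}.
$$

Let $\psi=\phi|_{p=a}$, and put
$$
m=x^2+a,\qquad A=x^2a+\tfrac12a^2,\qquad f=A_t=ma_t .
$$
Conversely, $m=\sqrt{(x^2)^2+2A}$ and $a=2A/(m+x^2)$. The kinematic condition is
$$
f=N\psi.\tag{2.1}
$$
Define
$$
B=\frac{f+\nabla a\cdot\nabla\psi}{4a+\nabla a\cdot\nabla a},\qquad V=\nabla\psi-B\nabla a,\qquad h=-\frac{V\cdot V+4aB^2}{2m}-gz_\Sigma.\tag{2.2}
$$
When (2.1) holds, $B$ and $V$ are the traces of $\phi_p$ and $\nabla_x\phi$, and Bernoulli's law reads $\psi_t=h+Bf/m$.

Differentiating the definition of $N\psi$ and using $\mathcal L\phi=0$ gives the usual shape derivative formula
$$
\partial_t(N\psi)=N\big(\psi_t-a_t\phi_p|_\Sigma\big)-\operatorname{div}\big(a_t\nabla_x\phi|_\Sigma\big).\tag{2.3}
$$
We shall therefore solve
$$
A_t=f,\qquad f_t=Nh-\operatorname{div}(fV/m),\qquad\psi_t=h+Bf/m,\tag{2.4}
$$
and then check that (2.1) propagates. Together, (2.1) and (2.4) imply (1.1).

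## 3. The Dirichlet–Neumann operator outside a thin cavity

Let $S_\sigma=\{x\in\mathbb C^2:|\operatorname{Im}x|<\sigma\}$. Our scalar unknowns are holomorphic on such a strip, and real and radial on $\mathbb R^2$. Given $X\ge10$, $|c-X|\le1$ and $0<\ell\le2$, define on $\mathbb R^2$
$$
d=\ell+\big||x|-c\big|,\qquad \underline d=\min(1,d),\qquad w=\frac{X\ell}{(|x|+X)\,d}\le1 .
$$
For $\nu\in\{\frac14,\frac54,\frac94\}$ and $x\in\mathbb R^2$, put
$$
\|F\|_\nu(x)=\sum_{i\le\lfloor\nu\rfloor}\underline d(x)^i\sup_Q|\nabla^iF|+\underline d(x)^\nu\,[\nabla^{\lfloor\nu\rfloor}F]_{C^{1/4}(Q)},
$$
where $Q=\{x'\in S_\sigma:|\operatorname{Re}x'-x|<\underline d(x)/100\}$. We write $F=O_\nu(W)$ for $\|F\|_\nu\lesssim W$.

These are algebra norms. All our weights vary by a bounded factor over distances $\underline d/10$. By covering, a bound valid at every $x$ is therefore insensitive to the choice of the factor $1/100$.

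**Proposition 3.** For each $K\ge1$ there is $\kappa_0>0$ such that the following holds, with constants depending only on $K$. Let $\Lambda\ge1$ and $0<\sigma\le\kappa_0\ell$. Let $a$ be as in Section 2, holomorphic and zero-free on $S_\sigma$. Put $R=\sqrt a$, and assume that on $\mathbb R^2$
$$
\|\nabla\log a\|_{5/4}\le\frac K{\underline d+R},\qquad R\le Kd,\qquad\Lambda\le K\Big(\log\big(2+\underline d/R\big)+w^{-1/2}\Big).\tag{3.1}
$$
Let $\|h\|_{5/4}\le w^{3/2}$.

**(i)** $Nh$ extends holomorphically to $S_\sigma$, and $Nh=O_{1/4}\big((1+R/\underline d)\,w/\Lambda\big)$.

**(ii)** At a real point where $a\approx\underline d^{\,2}e^{-\Lambda}$ and $\sigma\gtrsim\underline d$,
$$
\underline d^{\,i}\,\big|\nabla^i(\Lambda Nh+4h)\big|\le C\Lambda^{-1/2}\qquad(i=0,1,2).
$$
Here $C$ also depends on the constants in these two conditions.

*Proof.* Let $u$ be the bounded harmonic extension of $h$.

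**Step 1: a barrier.** Put $\mu=w^{3/2}$ and $\rho=|x|$. The function
$$
W(x,y)=\int_{\mathbb R^2}\frac{\mu(x')\,dx'}{|x-x'|^2+y^2}=\int_0^\infty\frac{2\pi\rho'\mu(\rho')\,d\rho'}{\sqrt{((\rho-\rho')^2+y^2)((\rho+\rho')^2+y^2)}}
$$
solves $\mathcal LW=0$. Since $\int\mu\,d\rho'\lesssim\ell$ and $\int\rho'\mu\,d\rho'\lesssim X\ell$, the range $|\rho'-\rho|\ge d/4$ contributes $O(w)$. On the remaining range $\mu(\rho')\approx\mu(\rho)$. As $d/\underline d\lesssim1/w$, we obtain
$$
W\lesssim w+\mu\log(2+d/y)\lesssim w\log(2+\underline d/y).
$$

On the surface we have $y=R\lesssim d$. There the range $|\rho'-c|\le\ell$ contributes $\gtrsim w$, and the disc $|x'-x|<d/4$ contributes $\gtrsim\mu\log(1+d^2/16R^2)$. So $W\gtrsim\Lambda\mu$ on the surface, by (3.1). The maximum principle gives
$$
|u(x,y)|\lesssim\frac{w}{\Lambda}\log(2+\underline d/y)\quad\text{in }\Omega.\tag{3.2}
$$

**Step 2: flattening.** Fix $x_0\in\mathbb R^2$ and put $M=w(x_0)/\Lambda$. Translate $x_0$ to $0$, and take $\varepsilon\underline d(x_0)$ as the unit of length for $x$ and $y$. Here $\varepsilon=\varepsilon(K)\le10^{-3}$ will be fixed in Step 3. The operator $N$ is invariant under this scaling. With $\kappa_0=\varepsilon^2/2$, the rescaled width satisfies $\sigma\le\varepsilon$.

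Put $R_0=R(0)$, $J=R/R_0$ and $b=\nabla\log J$. For $|\operatorname{Re}x|<10$, (3.1) gives
$$
|b|\lesssim\varepsilon,\qquad(1+R_0)|b|\lesssim1,\qquad(1+R_0)|\nabla b|\lesssim\varepsilon,\tag{3.3}
$$
with constants independent of $\varepsilon$.

Let $U(x,y)=u(x,J(x)y)$ for $y\in I=(R_0,R_0+1)$. Write $D=(\nabla_x,\partial_y)$, and let $\operatorname{Div}$ be the divergence for the measure $y\,dy\,dx$. Then
$$
\operatorname{Div}(\mathcal ADU)=0,\qquad\mathcal A=\begin{pmatrix}J^2\,\mathrm{Id}&-J^2yb\\-J^2yb^T&1+J^2y^2\,b\cdot b\end{pmatrix},\qquad Nh=2y(\mathcal ADU)_3\big|_{y=R_0}.
$$

By (3.1) and (3.2), $\|h\|_{C^{5/4}}\lesssim M\log(2+1/R_0)$ on $\{|\operatorname{Re}x|<10\}$, and $|U|\lesssim M\log(2+1/y)$ at real points. Interior and boundary $C^{1,1/4}$ estimates [19, §8.11], on balls of radius comparable to $\min(1,y)$, give
$$
|DU|\lesssim M\,\frac{\log(2+1/y)}{\min(1,y)}\qquad(|x|\le9).
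$$
Put $\mathcal H=L^2(I,y\,dy)$. Interpolating between the bounds on $U$ and $DU$, we find
$$
\|U\|_{C^{3/4}(\{|x|\le9\};\mathcal H)}\lesssim M(1+R_0)^{1/2}.\tag{3.4}
$$

**Step 3: a solvability estimate, uniform in $R_0$.** Let $\mathcal C=C^{3/4}(\mathbb R^2;\mathcal H)$. Its norm is equivalent to $\sup_{j\ge0}2^{3j/4}\|\Delta_j\,\cdot\,\|_{L^\infty\mathcal H}$, where $\Delta_j$ are the inhomogeneous Littlewood–Paley projections in $x$. By (3.3), the matrix $\mathcal A^0(y)=\mathcal A(0,y)$ is real, symmetric and uniformly elliptic. We claim that
$$
\operatorname{Div}(\mathcal A^0DU')=\operatorname{Div}F+F_0,\qquad U'|_{\partial I}=0
$$
has a unique solution with $DU'\in\mathcal C$, and that
$$
\|DU'\|_{\mathcal C}\lesssim\|F\|_{\mathcal C}+\|F_0\|_{L^\infty\mathcal H}.\tag{3.5}
$$

If $\theta(y)$ vanishes for $y\ge R_0+\delta$, then Cauchy–Schwarz and the monotonicity of the weight give
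$$
\|\theta\|_{\mathcal H}\le\delta\|\theta'\|_{\mathcal H}.\tag{3.6}
$$
After a Fourier transform in $x$, with dual variable $k$, the problem is therefore coercive for the norm $\langle k\rangle\|\theta\|_{\mathcal H}+\|\theta'\|_{\mathcal H}$. Apply the Lax–Milgram lemma and differentiate the equation in $k$. This shows that $\hat F\mapsto\widehat{DU'}$ is an operator-valued symbol of order $0$, and $\hat F_0\mapsto\widehat{DU'}$ is one of order $-1$. The $j$th dyadic pieces have kernels whose operator norms have integrals $O(1)$ and $O(2^{-j})$, respectively. This proves the claim.

By a Neumann series, the claim remains true for every complex matrix within $O(\varepsilon)$ of $\mathcal A^0$ in $L^\infty_yC^1_x$, provided $\varepsilon$ is small. We now fix such an $\varepsilon$.

To handle boundary values, put
$$
\mathsf c=\frac1{\log(1+1/R_0)},\qquad\theta_j(y)=\Big(1-\frac{\log(y/R_0)}{\log(1+2^{-j}/R_0)}\Big)_+ .
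$$
Concavity of the logarithm and (3.6) give
$$
\|\theta_j'\|_{\mathcal H}+2^j\|\theta_j\|_{\mathcal H}\lesssim\mathsf c^{1/2}2^{j/2}.
$$
So the extension $\mathcal Eh'=\sum_j\theta_j\Delta_jh'$ of a function $h'\in C^{5/4}(\mathbb R^2)$ satisfies
$$
\|D\mathcal Eh'\|_{\mathcal C}\lesssim\mathsf c^{1/2}\|h'\|_{C^{5/4}}.\tag{3.7}
$$
Dually, if $\operatorname{Div}\mathbf q=F_0$ with $\mathbf q=(\mathbf q',q_3)$, then integration by parts gives the flux:
$$
yq_3\big|_{y=R_0}=-\sum_j\int_I\Big(\theta_j'\,\Delta_jq_3+\theta_j\,\Delta_j(F_0-\operatorname{div}_x\mathbf q')\Big)\,y\,dy.
$$
Hence
$$
\big\|yq_3|_{y=R_0}\big\|_{C^{1/4}}\lesssim\mathsf c^{1/2}\big(\|\mathbf q\|_{\mathcal C}+\|F_0\|_{L^\infty\mathcal H}\big).\tag{3.8}
$$

**Step 4: complex deformation.** Choose smooth cutoffs $\chi$ and $\zeta$, fixed as functions of $(x,y-R_0)$, as follows.

- $\chi=1$ on $\{|x|\le2,\ y\le R_0+\frac14\}$, and $\chi$ is supported in $\{|x|<3,\ y<R_0+\frac12\}$.
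- $\zeta$ is a product cutoff, equal to $1$ on $\{|x|\le4,\ y\le R_0+\frac12\}$ and supported in $\{|x|<5,\ y<R_0+\frac34\}$.

Then $\operatorname{Div}(\mathcal AD(\zeta U))=\operatorname{Div}F+F_0$, where
$$
F=2U\mathcal AD\zeta,\qquad F_0=-U\operatorname{Div}(\mathcal AD\zeta).
$$
The function $\operatorname{Div}(\mathcal AD\zeta)$ is uniformly bounded, because the off-diagonal entries of $\mathcal A$ contain a factor $y$. By (3.4), the right side of (3.5) is $O(M(1+R_0)^{1/2})$.

For $\lambda\in\mathbb C^2$ with $|\lambda|<\sigma$, put $\Phi_\lambda(x,y)=(x+\lambda\chi,\,y)$ and
$$
\mathcal A_\lambda=\det(D\Phi_\lambda)\,(D\Phi_\lambda)^{-1}(\mathcal A\circ\Phi_\lambda)(D\Phi_\lambda)^{-T},\qquad h_\lambda=\zeta\,h(x+\lambda\chi)\big|_{y=R_0}.
$$
Using a cutoff in $6\le|x|\le7$, extend $\mathcal A_\lambda$ by $\mathcal A^0$ to all $x$. By (3.3), it is within $O(\varepsilon)$ of $\mathcal A^0$ in $L^\infty_yC^1_x$. The families $\mathcal A_\lambda$ and $h_\lambda$ are pointwise holomorphic in $\lambda$, and bounded in $L^\infty_yC^1_x$ and $C^{5/4}$. They are therefore holomorphic with values in these spaces.

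Step 3 gives a unique solution $U_\lambda$, holomorphic in $\lambda$, of
$$
\operatorname{Div}(\mathcal A_\lambda DU_\lambda-F)=F_0,\qquad U_\lambda|_{y=R_0}=h_\lambda,\qquad U_\lambda|_{y=R_0+1}=0.
$$
Let $G_\lambda$ be twice the flux of $\mathcal A_\lambda DU_\lambda-F$. By (3.5), (3.7) and (3.8),
$$
\|G_\lambda\|_{C^{1/4}(\mathbb R^2)}\lesssim\mathsf cM\log(2+1/R_0)+\mathsf c^{1/2}M(1+R_0)^{1/2}\lesssim M(1+R_0)=:M'.
$$

For real $\lambda$, uniqueness gives $U_\lambda=(\zeta U)\circ\Phi_\lambda$, so $G_\lambda(x)=Nh(x+\lambda)$ for $|x|<2$. By the identity theorem, $G_{\lambda+\lambda'}(x)=G_\lambda(x+\lambda')$ for complex $\lambda$ and small real $\lambda'$. Thus $G(x+i\omega):=G_{i\omega}(x)$ is a holomorphic extension of $Nh$. Its $C^{1/4}$ norm is $O(M')$ on each slice $\omega=\text{const}$.

It remains to control imaginary increments. Let $|\operatorname{Re}x|<1$ and $\delta=\sigma-|\operatorname{Im}x|$. Mollify $G$ in the real directions at scale $\delta$, and apply Cauchy's estimate to the mollification error. This gives $|\nabla G(x)|\lesssim M'\delta^{-3/4}$. Given two imaginary parts $\omega,\omega'$, integrate this bound along the broken line through $\vartheta\omega$ and $\vartheta\omega'$, where $\vartheta=1-|\omega-\omega'|/2\sigma$. The result is $O(M'|\omega-\omega'|^{1/4})$.

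The local extensions agree on overlaps, and (i) follows.

**Step 5: proof of (ii).** By (i) and Cauchy's estimates, we may assume that $\Lambda$ is large. Take $\underline d(x_0)$ as the unit of length, and put $E=\Lambda Nh+4h$.

Let $\varphi$ be smooth and supported within $1/200$ of $x_0$. Let $\Theta=\varphi(x)\theta(p)$, where $\theta$ is smooth, equals $\log(1/p)$ for $p\le\frac12$, and vanishes for $p\ge1$. Green's identity gives
$$
\int\varphi\,\big(\log(1/a)\,Nh+4h\big)\,dx=\iint_\Omega u\,\mathcal L\Theta\,dx\,dp-\int h\log(1/a)\,\nabla a\cdot\nabla\varphi\,dx.
$$
On the support of $\varphi$ we have $\log(1/a)=\Lambda+O(1)$ and $\nabla a=O(e^{-\Lambda})$. So (3.2) and (i) imply
$$
\Big|\int\varphi E\,dx\Big|\lesssim\Lambda^{-1}\|\varphi\|_{W^{2,1}}.
$$
Also, the derivatives of $E$ of order at most $6$ are bounded near $x_0$, by (i) and Cauchy's estimates. Mollify at scale $\delta$ with a kernel whose moments of orders $1,2,3$ vanish. For $i\le2$ this gives
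$$
|\nabla^iE(x_0)|\lesssim\Lambda^{-1}\delta^{-4}+\delta^4.
$$
Take $\delta=\Lambda^{-1/8}$. ∎

## 4. The initial data

Put $\gamma=1+\big(\frac{x^2-X^2}{2X}\big)^2$, and define
$$
\bar a=x^2-Y+e^{-x^2/Y}\Big(Y+\frac1{1+x^2}\Big),\qquad\bar\psi=\frac{\log X}{2}\,\frac{e^{-x^2/Y}}{\gamma}.\tag{4.1}
$$
With $u=x^2\ge0$, the inequality $1-e^{-s}\ge se^{-s}$ gives
$$
\frac{d}{du}(u\bar a)\ge e^{-u/Y}\Big(\frac{u^2-1}Y+\frac1{(1+u)^2}\Big)>0 .
$$
So $x\mapsto\sqrt{\bar a}\,x$ is an analytic diffeomorphism of $\mathbb R^2$, and the surface is a graph. Both $\bar\psi$ and the height $z_\Sigma=-\frac12e^{-u/Y}\big(Y+\frac1{1+u}\big)$ are analytic Schwartz functions of the horizontal position. The surface is a deep well, of radius close to $1$ where $|x|\approx X$.

We call real radial data $(a^{\rm in},\psi^{\rm in})$ *admissible* if they are holomorphic on $S_{1/10}$ and
$$
\sup_{S_{1/10}}\ \langle x\rangle^3\big(|a^{\rm in}-\bar a|+|\psi^{\rm in}-\bar\psi|\big)\le X^{-10}.\tag{4.2}
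$$
Let $A^{\rm in}$ correspond to $a^{\rm in}$, and put $f^{\rm in}=N\psi^{\rm in}$. We also use
$$
\Pi=1+\sqrt{\bar a},\qquad\hat A=\gamma A,\qquad\hat f=\gamma f .
$$

Near $|x|=X$ we regard radial functions as functions of one complex variable $\rho=\sqrt{x^2}$. Since $|\operatorname{Im}\sqrt{x^2}|\le|\operatorname{Im}x|$, the Hölder norms in $x$ and in $\rho$ are equivalent on strips of the same width.

**Lemma 4.** There is an absolute $\kappa_1>0$ such that the following hold uniformly for admissible data and large $X$. The norms are taken with $(c,\ell,\sigma)=(X,1,\kappa_1)$.

1. On $\mathbb R^2$, $a^{\rm in}\approx\bar a\approx\langle x\rangle^{-2}+|x|^4/(Y+|x|^2)$. Consequently $\Pi\lesssim\langle x\rangle$ and $A^{\rm in}\approx\langle x\rangle^2\bar a\gtrsim\Pi^2$. Moreover, $\nabla\log a^{\rm in}$ and $\nabla\log A^{\rm in}$ are $O_{5/4}(\langle x\rangle^{-1})$.
2. $\psi^{\rm in}=O_{9/4}(w^{3/2}\log X)$ and $f^{\rm in}=O_{9/4}(\Pi w)$.
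3. As $X\to\infty$, $\hat A^{\rm in}=1+(\rho-X)^2+o(1)$ and $\hat f^{\rm in}=-1+o(1)$ on $\{|\operatorname{Re}\rho-X|\le5,\ |\operatorname{Im}\rho|\le\kappa_1\}$.
4. $|f^{\rm in}|\le A^{\rm in}/3$ at real points with $||x|-X|\ge3/2$.

*Proof.* The size of $\bar a$ follows from $s-1+e^{-s}\approx s^2/(1+s)$ for $s\ge0$. The corresponding upper bound holds in modulus for $\operatorname{Re}s\ge-1$. Hence $|\bar a(x')|\lesssim\bar a(x)$ for real $x$ and complex $x'$ with $|x'-x|\le\langle x\rangle/10$. Cauchy's estimates and (4.2) now give part 1.

The bound on $\psi^{\rm in}$ follows from $|\gamma|\approx w^{-2}$ and (4.2). We also note the dichotomy
$$
\bar a\approx X^{-2}\ \text{ if }X/2\le|x|\le2X,\qquad w\lesssim X^{-1}\ \text{ otherwise}.\tag{4.3}
$$
Together with part 1, it gives (3.1) with $\Lambda=2\log X$ and an absolute $K$.

Apply Proposition 3 to $\psi^{\rm in}/\Lambda$ on a strip of width $2\kappa_1$. Part (i) and Cauchy's estimates give the bound on $f^{\rm in}$. Part (ii) gives $f^{\rm in}=-1/\gamma+o(1)$ for real $X/2\le|x|\le2X$. For $|\operatorname{Re}x|$ in this range, $A^{\rm in}=1+O(X^{-2})$. Vitali's theorem now gives part 3.

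Part 4 follows from these limits when $||x|-X|$ is bounded, and from $|f^{\rm in}|\lesssim wA^{\rm in}$ when it is large. ∎

## 5. One step of the construction

We choose constants in the following order: $\kappa\le\min(\kappa_1/4,10^{-3})$ small, $C_1$ large, $\delta_0$ small, $X$ large, and finally $g\in[0,g_0(X)]$ with $g_0(X)>0$ small. The letter $C$ denotes constants depending only on $\kappa$ and $C_1$. Fix admissible data.

### Parameters

Set $t_0=0$. At time $t_n$, let $c_n$ be the minimum point of $\hat A(t_n,\cdot)$ at the neck. It is provided by Lemma 4 for $n=0$, and by Section 6 afterwards. Evaluating at $(t_n,c_n)$, define
$$
A_n=\hat A,\quad\ell_n^2=\frac{2\hat A}{\hat A_{\rho\rho}},\quad q_n=-\hat f,\quad\tau_n=\frac{A_n}{q_n},\quad M_n=\frac{q_n}{\tau_n},\quad\Lambda_n=\log\frac{X^2\ell_n^2}{A_n}.
$$
Put $t_{n+1}=t_n+\frac34\tau_n$ and $I_n=[t_n,t_{n+1}]$. On $I_n$ we use the weights $\underline d_n,w_n$ and the norms of Section 3, with
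$$
(c,\ell)=(c_n,\ell_n),\qquad\sigma(t)=\kappa\ell_n\Big(1-\frac{t-t_n}{2\tau_n}\Big).
$$
The rescaled profile is
$$
\mathbf A_n(s,\xi)=\hat A(t_n+\tau_ns,\ c_n+\ell_n\xi)/A_n .
$$
On the rectangle $\mathcal R=\{|\operatorname{Re}\xi|<3,\ |\operatorname{Im}\xi|<\kappa\}$, put
$$
\alpha_n=[\partial_\xi^2\mathbf A_n(0,\cdot)]_{C^{1/4}(\mathcal R)},\qquad\beta_n=\|\partial_s\partial_\xi\mathbf A_n(0,\cdot)\|_{C^{1/4}(\mathcal R)},\qquad e_n=\alpha_n+\beta_n+\Lambda_n^{-1}.
$$
By the choice of parameters, on $\mathcal R$ we have
$$
\mathbf A_n(0,\xi)=1+\xi^2+O_{9/4}(\alpha_n),\qquad\partial_s\mathbf A_n(0,\xi)=-1+O_{5/4}(\beta_n).\tag{5.1}
$$
By Lemma 4, as $X\to\infty$ we have $c_0-X\to0$, $\ \ell_0,A_0,q_0\to1$, $\ \Lambda_0-2\log X\to0$, and $e_0\to0$.

**Induction hypothesis $(H_n)$.** There is a solution of (2.1) and (2.4) on $[0,t_n]$, holomorphic on $S_{\sigma(t)}$, with the following properties.

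- For $k\le n$, we have $\Lambda_k>0$, $\ e_k\le\delta_0$, and $0<q_k\le2\min_{j\le k}q_j$.
- For $k<n$, we have $|c_{k+1}-c_k|\le\ell_k/100$. The numbers $2\ell_{k+1}/\ell_k$, $\ 4\tau_{k+1}/\tau_k$, $\ q_{k+1}/q_k$ and $e^{\Lambda_{k+1}-\Lambda_k}$ lie in $[0.99,1.01]$.
- For $k<n$, on $I_k$,
$$
\|f_t\|_{1/4}\le C_1M_k\Lambda_k^{-1}\,\Pi\,w_k,\qquad\|\psi_t\|_{5/4}\le C_1M_k\,w_k^{3/2}.\tag{5.2}
$$

Thus $(H_0)$ holds. Assume $(H_n)$. In this section we extend the solution to $I_n$.

Say that $x\in\mathbb R^2$ has *level* $j$ if $j\le n$ is the largest index with $||x|-c_j|\le2\ell_j$. Call $x$ *outer* if there is no such index. These annuli are nested, and $\underline d_k$ is nonincreasing in $k$. For $k\le n$,
$$
\begin{aligned}
&\text{at level }j:&&\underline d_k\approx\max(\ell_j,\ell_k),\quad w_k\approx\min(1,\ell_k/\ell_j),\quad\Pi\approx\gamma\approx1;\\
&\text{at outer points:}&&\underline d_k=1,\quad w_k\approx\ell_kw_0 .
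\end{aligned}\tag{5.3}
$$
By $(H_n)$, the sequences
$$
M_k\ell_k^{3/2},\qquad M_k\ell_k/\Lambda_k,\qquad q_k/\ell_k,\qquad\Lambda_kq_k/\ell_k,\qquad\ell_k/\tau_k\tag{5.4}
$$
increase geometrically. Also $\Lambda_n\le\Lambda_j+n-j$ and $t_{n+1}-t_j\le1.01\,\tau_j$.

### Integration in time gains a derivative

**Lemma 5.** Let $j\le n'\le n$ and $\nu\in\{\frac14,\frac54\}$. Let $x$ be a point where $\underline d_k\approx\underline d:=\underline d_{n'}\ge\ell_j/2$ for $j\le k\le n'$. Suppose that $G=O_\nu(W_k/\tau_k)$ on $I_k$ for these $k$, on the box about $x$ with doubled real radius. Then for $t\in I_{n'}$,
$$
\int_{t_j}^tG\,dt'=O_{\nu+1}\Big(\sum_kW_k+\max_k\frac{W_k\,\underline d}{\kappa\ell_k}\Big)\quad\text{at }x.
$$

*Proof.* Derivatives of order at most $\lfloor\nu\rfloor$ can be integrated directly. Put $\Gamma=\nabla^{\lfloor\nu\rfloor}G(t')$ and $\delta=\sigma(t')-\sigma(t)$. For $x',x''$ in the box at time $t$, Cauchy's estimates give $|\nabla\Gamma(x')|\lesssim[\Gamma]_{C^{1/4}}\,\delta^{-3/4}$ and
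$$
|\nabla\Gamma(x')-\nabla\Gamma(x'')|\lesssim[\Gamma]_{C^{1/4}}\min\big(\delta^{-3/4},\ |x'-x''|\,\delta^{-7/4}\big).
$$
On $I_k$ we have $dt'=\frac{2\tau_k}{\kappa\ell_k}|d\delta|$, and different $k$ give disjoint ranges of $\delta$. The integral of the last minimum over $0<\delta<\infty$ is $O(|x'-x''|^{1/4})$. The lemma follows. ∎

When we apply the lemma twice in succession, we begin with boxes of four times the radius. The bounds (5.2) hold on these by covering.

### Bounds for trial functions

A *trial pair* is a real radial continuation of $(f,\psi)$ to $I_n$ that is holomorphic on $S_{\sigma(t)}$, is Lipschitz in $t$, and satisfies (5.2) with $k=n$ for almost every $t$. It determines $A=A^{\rm in}+\int_0^tf$.

**Lemma 6.** Let $(f,\psi)$ be a trial pair and $t\in I_n$. At level $j$, put $s=(t-t_j)/\tau_j$, $\ \xi=(\rho-c_j)/\ell_j$ and $\bar e_j=\max_{j\le k\le n}e_k$. Then
$$
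\frac{\hat f}{q_j}=-1+O_{5/4}(C\bar e_j),\qquad\frac{\hat A}{A_j}=1-s+\xi^2+O_{9/4}(C\bar e_j),\qquad\nabla\psi=O_{5/4}\Big(\frac{\Lambda_jq_j}{\ell_j}\Big),\tag{5.5}
$$
and $A\approx A_j$. At outer points,
$$
f=O_{5/4}(\Pi w_0),\qquad A-A^{\rm in}=O_{9/4}(\Pi w_0),\qquad\psi=O_{9/4}(\Lambda_0w_0^{3/2}),\tag{5.6}
$$
and $A\approx A^{\rm in}$. The implied constants are absolute.

*Proof.* At level $j$, put $\iota=\max_{j\le k\le n}\Lambda_k^{-1}$. Apply Lemma 5 to $f_t$ with $W_k=C_1q_kw_k/\Lambda_k$, and use $q_k\le2q_j$. Next apply it to $\hat f+q_j$ with $W_k=Cq_j(\beta_j+\iota)\tau_k$, and use (5.4). We obtain
$$
\hat f(t)-\hat f(t_j)=O_{5/4}(Cq_j\iota),\qquad\hat A(t)-\hat A(t_j)+A_js=O_{9/4}\big(CA_j(\beta_j+\iota)\big).\tag{5.7}
$$
With (5.1), this gives the first two statements of (5.5). If $j=n$, then $s\le3/4$. If $j<n$, then $s\le1.01$ and $|\xi|\ge0.9$ on the real part of the box. In both cases $1-s+\xi^2\ge1/4$, so $A\approx A_j$ for small $\delta_0$.

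We turn to $\nabla\psi$. By Lemma 5, each interval $I_k$ with $k<j$ contributes $O_{5/4}(Cq_k/\ell_k)$, and $[t_j,t]$ contributes $O_{5/4}(Cq_j/\ell_j)$. The initial value contributes $O_{5/4}(\Lambda_0)$. Sum these using (5.4), and note that $C\le\Lambda_j$ for small $\delta_0$.

At outer points, the same applications of Lemma 5, starting at $t_0$, give
$$
f-f^{\rm in}=O_{5/4}(C\delta_0\Pi w_0),\quad A-A^{\rm in}-tf^{\rm in}=O_{9/4}(C\delta_0\Pi w_0),\quad\psi-\psi^{\rm in}=O_{9/4}(Cw_0^{3/2}).
$$
Lemma 4 and $t\le1.1$ now give (5.6) and $A\ge A^{\rm in}/2$. ∎

**Lemma 7.** For every trial pair, the right sides of (2.4) are holomorphic on $S_{\sigma(t)}$, and
$$
Nh-\operatorname{div}(fV/m)=O_{1/4}(M_n\Lambda_n^{-1}\Pi w_n),\qquad h+Bf/m=O_{5/4}(M_nw_n^{3/2}),\tag{5.8}
$$
with constants independent of $C_1$. For real $|\rho-c_n|\le\ell_n$,
$$
Nh-\operatorname{div}(fV/m)=\frac{f^2}{2\Lambda_nA}+O(CM_n\Lambda_n^{-3/2}),\tag{5.9}
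$$
and the error obeys the same bound after one or two derivatives $\ell_n\partial_\rho$.

*Proof.* Suppose that $F=O_{5/4}(W)$ and that $F\gtrsim W$ at real points, with absolute constants. Then $\operatorname{Re}F\gtrsim W$ on the strip, if $\kappa$ is small. We apply this in turn to $A$, $\ (x^2)^2+2A$, $\ m+x^2$ and $4a+\nabla a\cdot\nabla a$. It shows that the roots and quotients in Section 2 are holomorphic and obey the natural bounds.

*Level $j$.* Lemma 6 gives $m\approx X^2$, $\ a\approx\ell_j^2e^{-\Lambda_j}$ and $\nabla\log a=O_{5/4}(1/\ell_j)$. Hence
$$
B=\frac f{4a}\big(1+O_{5/4}(\Lambda_je^{-\Lambda_j})\big),\qquad V=O_{5/4}(\Lambda_jq_j/\ell_j),\qquad am=A\big(1+O_{5/4}(e^{-\Lambda_j})\big).
$$
Note that $q_j^2/(X\ell_j)^2=M_je^{-\Lambda_j}$. Also $gz_\Sigma=O_{5/4}(gY)=O_{5/4}(M_j/\Lambda_j)$ if $g\le X^{-9}$. Therefore
$$
h=-\frac{f^2}{8A}+O_{5/4}\Big(\frac{M_j}{\Lambda_j}\Big),\qquad h,\ \frac{Bf}m=O_{5/4}(M_j),\qquad\operatorname{div}\frac{fV}m=O_{1/4}\big(M_j\Lambda_je^{-\Lambda_j}\big).\tag{5.10}
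$$

*Outer points.* Lemmas 4 and 6 give $m\approx\langle x\rangle^2$, $\ a\approx\bar a$ and $\nabla\log a=O_{5/4}(1/\Pi)$. By (4.3), $\nabla a\cdot\nabla\psi=O_{5/4}(\Pi w_0)$. Consequently
$$
B=O_{5/4}(\Pi w_0/\bar a),\qquad V=O_{5/4}\big(w_0+\Lambda_0w_0^{3/2}\big)=O_{5/4}\big(\langle x\rangle\min(w_0,\Lambda_0^{-1})\big),
$$
where the last step uses (4.3) again. Since $\Pi^2\lesssim m\bar a$, the functions $V\cdot V/m$, $\ aB^2/m$ and $Bf/m$ are all $O_{5/4}(w_0^2)$.

For the gravity term, we have
$$
a-a^{\rm in}=\frac{2(A-A^{\rm in})}{m+m^{\rm in}}=O_{5/4}(w_0/\langle x\rangle).
$$
As $w_0\gtrsim X^{-1}\langle x\rangle^{-2}$, it follows that $z_\Sigma=O_{5/4}(C_Xw_0^{3/2})$, with $C_X$ depending only on $X$. For $g\le g_0(X)$ we conclude that
$$
h,\ Bf/m=O_{5/4}(w_0^{3/2}),\qquad\operatorname{div}(fV/m)=O_{1/4}(\Pi w_0/\Lambda_0).\tag{5.11}
$$

By (5.3) and (5.4), the estimates (5.10) and (5.11) give all of (5.8) except the bound on $Nh$. They also give $h=O_{5/4}(M_nw_n^{3/2})$ everywhere.

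*The term $Nh$.* We check (3.1) with $\Lambda=\Lambda_n$ and an absolute $K$. The first two conditions follow from the bounds on $a$ above. For the third, at level $j$ we have
$$
\Lambda_n\le\Lambda_j+n-j\lesssim\log(2+\underline d_n/R)+w_n^{-1/2}.
$$
At outer points the same conclusion follows from $\Lambda_n\le\Lambda_0+n$, (4.3) and (5.3).

Take $\kappa\le\kappa_0(K)$. Since $1+R/\underline d_n\approx\Pi$, Proposition 3(i) completes the proof of (5.8). Proposition 3(ii), together with (5.10) and Cauchy's estimates, gives (5.9). ∎

We now fix $C_1$ larger than the constants in (5.8).

**Proposition 8.** The solution of (2.1) and (2.4) extends smoothly to $I_n$, and satisfies (5.2) with $k=n$.

*Proof.* **Existence.** The trial pairs form a nonempty convex set. It is compact for locally uniform convergence on $I_n\times\mathbb R^2$, by the theorems of Montel and Arzelà–Ascoli. To see that it is closed, express (5.2) through difference quotients.

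Integrate the right sides of (2.4) from $t_n$. By Lemma 7, this maps the set of trial pairs into itself.

The map is continuous. Indeed, if trial pairs converge, then all their $x$-derivatives converge locally uniformly. The harmonic extensions of the corresponding functions $h$ are uniformly bounded. By boundary regularity and the uniqueness of bounded solutions, they converge locally with their derivatives up to the boundary. So $Nh$ converges. The same argument shows that the right sides of (2.4) are continuous in $t$.

The Schauder–Tychonoff theorem gives a solution of (2.4) that is $C^1$ in $t$.

**The constraint.** Here $C_n$ denotes constants that may depend on $n$ and $X$. Formula (2.3) is valid. Indeed, $\psi_t$, $R_t$, and $\phi_y$ near the boundary are bounded. So the time difference quotients of $\phi$ are bounded, by the maximum principle. By Schauder estimates, they converge to the bounded harmonic extension of $\psi_t-a_t\phi_p|_\Sigma$.

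Put $E=f-N\psi$ and $\theta=a_t/(4a+\nabla a\cdot\nabla a)$. From (2.2),
$$
a_t\phi_p|_\Sigma=a_tB-\theta E,\qquad a_t\nabla_x\phi|_\Sigma=a_tV+\theta E\nabla a.
$$
Subtracting (2.3) from (2.4) gives
$$
E_t=-N(\theta E)+\operatorname{div}(\theta E\nabla a),\qquad E(t_n)=0 .
$$
We have $\theta=O_{5/4}(C_nw_n/\Pi)$ and $\theta\nabla a=O_{5/4}(C_n)$.

For $\sigma'\le\sigma_*:=\kappa\ell_n/2$, let $\mathcal N(t,\sigma')=\sup_x\|E(t)\|_{1/4}/(\Pi w_n)$, computed on $S_{\sigma'}$. This quantity is bounded, by Proposition 3. That proposition and Cauchy's estimates give
$$
\mathcal N(t,\sigma')\le\frac{C_n}{\sigma''-\sigma'}\int_{t_n}^t\mathcal N(t',\sigma'')\,dt'\qquad(\sigma'<\sigma''\le\sigma_*).
$$
Iterate $k$ times, with equal steps from $\sigma_*/2$ to $\sigma_*$. Since $k^k/k!\le3^k$, we get
$$
\mathcal N(t,\sigma_*/2)\le\big(6C_n(t-t_n)/\sigma_*\big)^k\sup\mathcal N.
$$
Hence $E=0$ on an interval of fixed length, and on the whole strip by analyticity. Repeating the argument gives $E=0$ on $I_n$.

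Smoothness in $t$ follows by differentiating (2.4) repeatedly, using (2.3) and Proposition 3 on slightly narrower strips. ∎

## 6. Renormalization

We now prove $(H_{n+1})$. Implied constants in this section may depend on $\kappa$ and $C_1$. Write $\mathbf A=\mathbf A_n$.

### The profile errors contract

By (5.5), $\mathbf A(\frac34,\cdot)$ has a unique critical point $\xi_*$ in $[-1,1]$, and $\xi_*=O(e_n)$. Put $c_{n+1}=c_n+\ell_n\xi_*$. Then
$$
\frac{\ell_{n+1}}{\ell_n}=\frac12+O(e_n),\qquad\frac{A_{n+1}}{A_n}=\frac14+O(e_n),\qquad\frac{q_{n+1}}{q_n}=1+O(e_n).\tag{6.1}
$$
This gives the second item of $(H_{n+1})$.

In the old variable $\xi$, the new rectangle $\mathcal R$ lies inside $\{|\operatorname{Re}\xi|<2,\ |\operatorname{Im}\xi|<5\kappa/8\}$. There (5.7) holds with $j=n$ and $t=t_{n+1}$. Rescaling gives
$$
\beta_{n+1}\le\frac{q_n}{q_{n+1}}\frac{\ell_{n+1}}{\ell_n}\Big(\beta_n+\frac C{\Lambda_n}\Big),\qquad\alpha_{n+1}\le\frac{A_n}{A_{n+1}}\Big(\frac{\ell_{n+1}}{\ell_n}\Big)^{9/4}\Big(\alpha_n+C\beta_n+\frac C{\Lambda_n}\Big).
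$$
For small $\delta_0$ the two prefactors are at most $0.6$ and $0.85$, since $2^{-1/4}<0.85$. These inequalities also hold at all earlier steps, and $\Lambda_{k+1}/\Lambda_k\le1.01$. Therefore
$$
e_k\lesssim0.9^ke_0+\Lambda_k^{-1}\qquad(k\le n+1).\tag{6.2}
$$

### The neck becomes more slender

Put $\varepsilon_n=\Lambda_n^{-3/2}+e_n^2$ and $\mu_n=\frac12\mathbf A_{s\xi\xi}(0,0)$. By (5.5) and Cauchy's estimates, the functions $\mathbf A-(1-s+\xi^2)$ and $\mathbf A_s+1$ are $O(e_n)$ in $C^3_\xi[-1,1]$. In particular $\mu_n=O(e_n)$.

Multiplying (5.9) by $\gamma$, we find that in $C^2_\xi[-1,1]$,
$$
\mathbf A_{ss}=\frac{\mathbf A_s^2}{2\Lambda_n\mathbf A}+O(\Lambda_n^{-3/2})=\frac1{2\Lambda_n(1-s+\xi^2)}+O(\varepsilon_n).
$$
Integrate this equation and its second $\xi$-derivative in $s$, at $\xi=0$. At $s=3/4$ we obtain
$$
\begin{aligned}
\mathbf A_s&=-1+\frac{\log2}{\Lambda_n}+O(\varepsilon_n),\\
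\tfrac12\mathbf A_{s\xi\xi}&=\mu_n-\frac3{2\Lambda_n}+O(\varepsilon_n),\\
\tfrac12\mathbf A_{\xi\xi}&=1+\frac34\mu_n-\frac{\log2}{\Lambda_n}+\frac3{8\Lambda_n}+O(\varepsilon_n).
\end{aligned}
$$
Moving from $\xi=0$ to $\xi_*$ changes each left side by $O(e_n^2)$. By definition, $\Lambda_{n+1}-\Lambda_n=-\log\big(\frac12\mathbf A_{\xi\xi}(\frac34,\xi_*)\big)$. Using (6.1), we get
$$
\Lambda_{n+1}-\Lambda_n=-\frac34\mu_n-\frac3{8\Lambda_n}+\frac{\log2}{\Lambda_n}+O(\varepsilon_n),\qquad\mu_{n+1}-\mu_n=-\frac34\mu_n-\frac3{8\Lambda_n}+O(\varepsilon_n).
$$
So, with $\tilde\Lambda_n=\Lambda_n-\mu_n$,
$$
\tilde\Lambda_{n+1}-\tilde\Lambda_n=\frac{\log2}{\Lambda_n}+O(\varepsilon_n),\qquad\log\frac{q_{n+1}}{q_n}=-\frac{\log2}{\Lambda_n}+O(\varepsilon_n).\tag{6.3}
$$

These relations hold at every step $k\le n$, and $\varepsilon_k\lesssim\Lambda_k^{-3/2}+0.9^ke_0$ by (6.2). For small $\delta_0$, the main term in (6.3) dominates the error $O(\Lambda_k^{-3/2})$. Summing, we find
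$$
\tilde\Lambda_{n+1}\ge\tilde\Lambda_0-Ce_0,\qquad q_{n+1}\le e^{Ce_0}q_j\quad(j\le n).
$$
Hence $\Lambda_{n+1}\ge\Lambda_0-1$, and (6.2) gives $e_{n+1}\le Ce_0$. Since $e_0\to0$ as $X\to\infty$, one choice of $X$, independent of $n$, ensures that $e_{n+1}\le\delta_0$ and $q_{n+1}\le2q_j$.

This proves $(H_{n+1})$. The solution therefore exists on $[0,T)$, where $T=\lim t_n\le1.1$.

## 7. Proof of Theorem 1 and Corollary 2

Constants may now depend on $X$. We first treat $g\le g_0(X)$.

**Asymptotics of the parameters.** By (6.2) and (6.3),
$$
\tilde\Lambda_{n+1}^2-\tilde\Lambda_n^2=\log4+O\big(\Lambda_n^{-1/2}+0.9^n\Lambda_n\big).
$$
The first error term is less than $1$ by the choice of $\delta_0$, and the second is summable. So $\Lambda_n\approx\sqrt n$ for large $n$. It follows that $e_n=O(n^{-1/2})$ and $\varepsilon_n=O(n^{-3/4})$. Summing again, and using (6.1) and (6.3),
$$
\Lambda_n^2=n\log4+O(n^{3/4}),\qquad\log q_n=-\Lambda_n+O(n^{1/4}),\qquad\log\frac1{\tau_n}=n\log4+O(\sqrt n).
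$$
For $t\in I_n$ we have $\tau=T-t\approx\tau_n$. Therefore
$$
\Lambda_n=\sqrt L+O(L^{1/4}),\qquad A_n=q_n\tau_n=\tau\exp\big(-\sqrt L+O(L^{1/4})\big).\tag{7.1}
$$
The centres $c_n$ converge to a limit $c_*$, with $c_n-c_*=o(\ell_n)$. Put $z_*=\frac12(c_*^2-Y)$.

**Part (a).** For $t<T$ the function $a$ is positive and analytic, so the surface is embedded, connected and analytic. At infinity $r\approx|x|^2$. By the proof of Lemma 7, $z_\Sigma$ and the surface velocity are $O(|x|^{-3})$ there. Cauchy's estimates give the same bound for their derivatives.

The function $\psi$ and its gradient are also $O(|x|^{-3})$. Multiplying $\psi$ by a cutoff in $y-R(x)$ gives an extension with finite Dirichlet integral. The minimizing extension is bounded and harmonic, so it equals $\phi$. Thus the energy is finite.

**Parts (b) and (d).** Let $t\in I_n$. At level $j$,
$$
r^2=A-\tfrac12a^2=A\big(1+O(e^{-\Lambda_j})\big)\approx A_j.
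$$
Hence $r_{\min}^2\approx A_n$, and (7.1) gives (1.2).

Let $s,\xi$ be the variables of step $n$. A bounded range of $\xi$ meets only levels with $n-j$ bounded. On such a range, (5.5) and (6.1) give
$$
r^2=\frac{A_n}{\gamma(c_*)}\big(1-s+\xi^2+o(1)\big),\qquad z-z_*=c_*\ell_n\big(\xi+o(1)\big).
$$
Levels with $n-j$ large have $r^2\gg A_n$, so they do not affect the minimum. This proves (d) with $H=c_*\ell_n\sqrt{1-s}$, because $H/r_{\min}\approx e^{\Lambda_n/2}$.

**Part (c).** On the surface, $|v|^2=(V\cdot V+4aB^2)/m$. This is comparable to $M_j$ at level $j$, and is bounded at outer points. By the maximum principle,
$$
\|v(t)\|_{L^\infty}^2\approx M_n=A_n/\tau_n^2\approx(r_{\min}/\tau)^2 .
$$
At a minimum of $r$, the azimuthal principal curvature has modulus $1/r_{\min}$.

**Part (e).** Points at a fixed positive distance from the circle $|x|=c_*$ are outer or have level bounded independently of $n$. There Lemmas 6 and 7 give the stated uniform bounds and a positive lower bound on $a$. Since $a_t=f/m$ is bounded, the surface has a limit at time $T$. At level $j$, this limit satisfies $r/|z-z_*|\approx e^{-\Lambda_j/2}$, which tends to $0$ as $j\to\infty$. So it has a double cusp at $P_*$.

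**Part (f).** The construction applies to all admissible data (4.2). The choice (4.1) gives the Schwartz graph in the theorem.

**General gravity and the corollary.** If $(\Omega,\phi)$ solves (1.1) with gravity $g$, then
$$
\lambda\,\Omega(\omega t),\qquad\lambda^2\omega\,\phi(\omega t,\,\cdot/\lambda)
$$
solves it with gravity $\lambda\omega^2g$. This rescaling preserves (a)–(f), with the neighbourhood (4.2) rescaled accordingly. Varying $\omega$ gives every $g>0$, and $g=0$ was included above. This proves Theorem 1.

Finally, take $\omega=\lambda^{-1/2}$, which preserves $g$, and let $\lambda\to0$. The amplitude scales by $\lambda$, the velocity and the lifespan by $\lambda^{1/2}$, and the energy by $\lambda^4$. The $H^s\times H^{s+1/2}$ norm of the data is $O(\lambda^{2-s})$. This proves Corollary 2. ∎

## References

1. S. Wu, *Well-posedness in Sobolev spaces of the full water wave problem in 3-D*, J. Amer. Math. Soc. 12 (1999), 445–495.
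2. S. Wu, *Global wellposedness of the 3-D full water wave problem*, Invent. Math. 184 (2011), 125–220.
3. P. Germain, N. Masmoudi, J. Shatah, *Global solutions for the gravity water waves equation in dimension 3*, Ann. of Math. 175 (2012), 691–754.
4. F. Zheng, *Long-term regularity of 3D gravity water waves*, arXiv:1910.01912.
5. M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.
6. A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, J. Gómez-Serrano, *Finite time singularities for the free boundary incompressible Euler equations*, Ann. of Math. 178 (2013), 1061–1134.
7. D. Coutand, S. Shkoller, *On the finite-time splash and splat singularities for the 3-D free-surface Euler equations*, Comm. Math. Phys. 325 (2014), 143–183.
8. J.-G. Liu, R. L. Pego, *In search of local singularities in ideal potential flows with free surface*, arXiv:2108.00445.
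9. D. Córdoba, A. Enciso, N. Grubic, *Finite-time singularity formation for angled-crested water waves*, arXiv preprint (2023).
10. Lord Rayleigh, *On the pressure developed in a liquid during the collapse of a spherical cavity*, Phil. Mag. 34 (1917), 94–98.
11. T. Luo, S. Yang, *Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow*, arXiv:2610.23605; *Cavity collapse and vorticity gradient blow-up in free-boundary Euler flow*, arXiv:2611.16868.
12. A. Carballeira, G. Castro-López, E. García-Juárez, J. Gómez-Serrano, M. Pasquariello, *Self-similar solutions for capillary water waves*, arXiv:2611.31192.
13. M. S. Longuet-Higgins, B. R. Kerman, K. Lunde, *The release of air bubbles from an underwater nozzle*, J. Fluid Mech. 230 (1991), 365–390.
14. J. Eggers, M. A. Fontelos, D. Leppinen, J. H. Snoeijer, *Theory of the collapsing axisymmetric cavity*, Phys. Rev. Lett. 98 (2007), 094502.
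15. S. Gekle, J. H. Snoeijer, D. Lohse, D. van der Meer, *Approach to universality in axisymmetric bubble pinch-off*, arXiv:0904.2305.
16. L. E. Schmidt, N. C. Keim, W. W. Zhang, S. R. Nagel, *Memory-encoding vibrations in a disconnecting air bubble*, Nature Physics 5 (2009), 343–346.
17. T. Nishida, *A note on a theorem of Nirenberg*, J. Differential Geom. 12 (1977), 629–633.
18. J. Bricmont, A. Kupiainen, *Universality in blow-up for nonlinear heat equations*, Nonlinearity 7 (1994), 539–575.
19. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
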